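\documentclass{amsart}
\usepackage[letterpaper, margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Ab}{\mathbb A}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Fb}{\mathbb F}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\ff}{\mathbf f}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\title{Cyclotomic points on intersections of quadrics}
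\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a number field. We prove that every intersection of $m$ quadrics in $\Pb^N_k$ with $N\ge 4m$, however singular, has a point over $k(\zeta_\ell)$, where $\ell$ is any prime that is large in terms of $m$ alone. Earlier bounds for solvable points were quadratic in $m$. More generally, Artin's conjectured bound for systems of quadratic forms, which is best possible, holds over every totally imaginary number field without primes of small norm. The main step is a Hasse principle for all semistable systems of $m$ quadratic forms in more than $4m$ variables.
\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a number field, with solvable closure $k^{\Sol}$, and let $X\subseteq\Pb^N_k$ be cut out by $m$ quadrics. Once $N$ is large, a point of $X$ can be found by extracting square roots. It is much less clear how large $N$ really has to be.

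\begin{question}\label{q:main}
For which $N$ does every intersection of $m$ quadrics in $\Pb^N_k$ have a solvable point?
\end{question}

The known answers come from eliminating the equations one or two at a time, and are quadratic in $m$. G\'omez-Gonz\'ales and Wolfson \cite{GW}, refining a method of Sylvester, show that $N\ge\frac12(m+1)^2$ suffices. Leep \cite{Le} finds a rational point when $k$ is totally imaginary and $N\ge 2m(m+1)$. Over $p$-adic fields, Artin's conjecture predicts a point as soon as $N\ge4m$, and Heath-Brown \cite{HB} proved this when the residue field is large. Linear bounds are also known for \emph{smooth} complete intersections over $\Qb$: Rydin Myerson \cite{RM}, improving on Birch \cite{Bi}, proved the Hasse principle in $9m$ variables, and Kim and Yeon \cite{KY} have recently reached $4m+1$. Over a number field, however, there is no limiting argument that carries rational points from smooth intersections to singular ones.

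In this paper we obtain Artin's bound for all intersections of quadrics, over any totally imaginary number field with large residue fields.

\begin{theorem}[Artin's bound over number fields]\label{thm:main}
For every $m\ge1$ there is a constant $q_0(m)\ge3$ with the following property. Let $F$ be a totally imaginary number field in which every non-zero prime ideal has norm at least $q_0(m)$, and let $X\subseteq\Pb^N_F$ be any intersection of $m$ quadrics.
\begin{enumerate}[label=(\alph*)]
\item If $N\ge4m$, then $X(F)\ne\emptyset$. In fact the Zariski closure of $X(F)$ has dimension at least $N-4m$.
\item If $N\ge4m+j(m+1)$, then $X$ contains a $j$-plane defined over $F$.
\end{enumerate}
\end{theorem}

If $\ell\ge q_0(m)$ is prime, then every number field containing $\zeta_\ell$ satisfies the hypothesis. Thus a single cyclic extension works for all $X$ at once.

\begin{corollary}[Cyclotomic points]\label{cor:main}
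Let $X\subseteq\Pb^N_k$ be an intersection of $m$ quadrics.
\begin{enumerate}[label=(\alph*)]
\item If $k$ is a number field and $N\ge4m$, then $X(k(\zeta_\ell))\neq\emptyset$ for every prime $\ell\ge q_0(m)$.
\item If $k$ is any field of transcendence degree $d$ over $\Qb$ and $N\ge2^{d+2}m$, then $X$ has a point over a cyclotomic extension of $k$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:sharp}
The bound $4m$ in Theorem~\ref{thm:main} is optimal for every $F$ and every $m$. Indeed, $m$ copies of the norm form of a quaternion division algebra, in separate variables, define a subscheme of $\Pb^{4m-1}$ with no $F$-point.

If all solvable extensions are allowed, then $4m$ is optimal up to a factor of two. For $m\ge5$, choose an extension of $k$ with Galois group $(\Zb/2)\wr S_m$. Over $k^{\Sol}$ the group becomes $(\Zb/2)^{m-1}\rtimes A_m$, so $k^{\Sol}$ has an extension $L$ of degree $m$ containing a non-square $a$. The equation $x^2=ay^2$ over $L$ amounts to $m$ quadrics in $\Pb^{2m-1}$ with no $k^{\Sol}$-point.
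\end{remark}

Theorem~\ref{thm:main} rests on a local-global principle. We call a system of forms \emph{semistable} if it is so in the sense of geometric invariant theory (Definition~\ref{def:ss}). This is an open condition. It holds for every smooth complete intersection, because the discriminant is an invariant \cite[\S3]{DW}. It also holds for many very singular systems, such as $m$ non-degenerate forms in disjoint sets of five variables.

\begin{theorem}[Hasse principle and density for semistable systems]\label{thm:hasse}
Let $F$ be any number field, and let $X\subseteq\Pb^N_F$ be defined by a semistable system of $m$ quadratic forms, with $N\ge4m$.
\begin{enumerate}[label=(\alph*)]
\item If the system has a non-singular zero over every completion of $F$, then $X(F)$ is Zariski dense in $X$.
\item In all cases, $X(F(\zeta_\ell))$ is Zariski dense in $X$ for every prime $\ell$ that is large in terms of $N$.
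\end{enumerate}
\end{theorem}

The proof has three steps. First, Kempf's theorem replaces $X$ by a semistable linear section. We take this reduction, and its combination with minimal models, from the work of Dietmann and Wooley \cite{DW} on cubic forms. Second, we find non-singular local zeros by a variant of Heath-Brown's method \cite{HB}. Third, we apply the circle method. As in \cite{BGHM} for a single form, we bound the exponential sum by the height of a lattice; theta function methods also underlie \cite{KY}. We average this height with the integral inequalities of Eskin, Margulis and Mozes \cite{EMM}, in a form close to those of \cite{BQ,KKLM}.

The new ingredient is the inequality that drives this last step, Proposition~\ref{prop:contraction}. It holds at the critical exponent and assumes only semistability, so forms of very small rank in the pencil cost nothing. We prove it by using the Kempf--Ness theorem to bound the integrand by the volume form of a subvariety of a Grassmannian, whose total volume is controlled by B\'ezout's theorem. Gressman \cite{Gr} combines the same two tools in harmonic analysis.

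Our methods are arithmetic, and do not improve \cite{GW} over arbitrary fields. They also do not give linear bounds in higher degree, although inserting Corollary~\ref{cor:main} into the recursion of \cite[\S5.4]{GW} lowers the total degree of the existence bound for quadrics, cubics and quartics from $8$ to $6$ over number fields. We do not know whether $N\ge2m$ suffices in Question~\ref{q:main}.

\section{Preliminaries}

\subsection{Notation}
We write $n=N+1$ for the number of variables, and set
\[
s=\frac{2m}{n},\qquad \kappa=\frac12-s .
\]
Thus $n>4m$ exactly when $\kappa>0$. A \emph{system} is a tuple $\ff=(f_1,\dots,f_m)$ of quadratic forms in $n$ variables. We let $B_j$ be the symmetric matrix with $x^\top B_jy=f_j(x+y)-f_j(x)-f_j(y)$, and put $f_\alpha=\sum\alpha_jf_j$ and $B_\alpha=\sum\alpha_jB_j$. A zero $x$ of $\ff$ is \emph{non-singular} if $B_1x,\dots,B_mx$ are linearly independent. Matrices carry the inner product $\langle A,A'\rangle=\tr(AA'^*)$. Finally, $e(t)=e^{2\pi it}$.

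\subsection{Semistable systems}
Two systems over a field $K$ are \emph{equivalent} if they are related by $\ff\mapsto h(\ff\circ g)$ with $(g,h)\in\GL_n(K)\times\GL_m(K)$. An \emph{invariant} is a homogeneous polynomial $\mathcal I$ of degree $D>0$ in the coefficients of $\ff$, with integer coefficients, that is fixed by $\SL_n\times\SL_m$. It satisfies
\begin{equation}\label{eq:inv}
\mathcal I\big(h(\ff\circ g)\big)=(\det g)^{2D/n}(\det h)^{D/m}\,\mathcal I(\ff).
\end{equation}

\begin{definition}\label{def:ss}
A system over a field $K$ of characteristic zero is \emph{semistable} if some invariant does not vanish at it. Equivalently, $0$ is not in the closure of its $\SL_n\times\SL_m$-orbit over $\overline K$.
\end{definition}

Semistability is unaffected by equivalence and by field embeddings. By \eqref{eq:inv}, the forms in a semistable system are linearly independent. The next result is the quadratic analogue of \cite[Proposition 3.3]{DW}.

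\begin{prop}\label{prop:reduction}
Let $\ff$ be a system with $n>4m$ over a field $K$ of characteristic zero. There is a non-zero subspace $U\subseteq K^n$ such that either $\ff|_U=0$, or a basis of the span of the $f_j|_U$ is a semistable system of $m'\le m$ forms with $\dim U>4m'$.
\end{prop}
\begin{proof}
For a subspace $U$, let $m'$ be the dimension of the span of the $f_j|_U$. Choose $U$ of least dimension subject to $\dim U>4m'$. We may assume that $m'>0$ and, after renaming, that $U=K^n$ and the $f_j$ are linearly independent.

Suppose $\ff$ is not semistable. By Kempf \cite[Corollary 4.3]{Ke}, some one-parameter subgroup of $\SL_n\times\SL_m$ defined over $K$ contracts $\ff$ to $0$. After an equivalence over $K$, we therefore have integers $a_i,b_j$ with $\sum a_i=\sum b_j=0$ such that $a_i+a_{i'}>b_j$ whenever $x_ix_{i'}$ occurs in $f_j$. Subtract $\min a_i$ from each $a_i$, and twice this number from each $b_j$. Now $a_i\ge0$ and $\sum b_j=s\sum a_i$. Let $w_j\ge0$ be the least value of $a_i+a_{i'}$ over the monomials of $f_j$, so that $\sum w_j>s\sum a_i$.

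For $\tau\ge0$, put $r(\tau)=\#\{j:w_j>2\tau\}$ and $c(\tau)=\#\{i:a_i>\tau\}$. Then
\[
\int_0^\infty r(\tau)\,d\tau=\frac12\sum w_j>\frac mn\sum a_i=\frac mn\int_0^\infty c(\tau)\,d\tau,
\]
so $c<nr/m$ for some $\tau$. The $r\geq1$ forms with $w_j>2\tau$ vanish on the subspace $U'=\{x: x_i=0\text{ whenever }a_i>\tau\}$, which is therefore proper. But $\dim U'=n-c>\frac nm(m-r)\ge4(m-r)$, contradicting minimality.
\end{proof}

\subsection{Balanced systems}
Call a non-zero tuple $(B_1,\dots,B_m)$ of complex $n\times n$ matrices \emph{balanced} if the three matrices $\sum B_jB_j^*$, $\sum B_j^*B_j$ and $(\langle B_i,B_j\rangle)_{i,j}$ are scalar. This says that the tuple is a critical point of the norm on its orbit. That is true for $\SL_n\times\SL_n\times\SL_m$ acting on all tuples, and also for $\SL_n\times\SL_m$ acting on symmetric ones. By the Kempf--Ness theorem \cite{KN}, for either action a tuple is semistable if and only if its orbit closure contains a balanced tuple.

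\begin{lemma}\label{lem:KN}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item If $\ff$ is semistable over $\Cb$, there is $c>0$ such that for all $S,S'\in\GL_n(\Cb)$,
\[
\det\big(\langle SB_iS',SB_jS'\rangle\big)_{i,j}^{1/2}\ \ge\ c\,|\det S\det S'|^{m/n}.
\]
\item If $\ff$ is semistable over a number field $F$ of degree $d$, then its restriction of scalars to $\Qb$, a system of $dm$ forms in $dn$ variables, is semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the closure of the $\SL_n\times\SL_m$-orbit of $(B_j)$ contains a balanced tuple. Hence $(B_j)$ is also semistable for $\SL_n\times\SL_n\times\SL_m$, and every tuple in this larger orbit has squared norm at least some $c_0>0$. By homogeneity we may assume $\det S=\det S'=1$. Choose $h\in\SL_m(\Cb)$ so that the Gram matrix of $h(SB_jS')_j$ is a scalar $\gamma$. Then $m\gamma\ge c_0$, and the Gram determinant in (a) equals $\gamma^m$.

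For (b), the restriction of scalars is equivalent over $\Cb$ to the union of the $d$ conjugates of $\ff$, placed in separate variables. Each conjugate degenerates to a balanced tuple, which we rescale so that $\sum B_jB_j^*=I$; its Gram matrix is then $(n/m)I$. The union of these tuples is balanced, so some invariant is non-zero on it. It is a limit of systems equivalent to the restriction of scalars, so by \eqref{eq:inv} the same invariant is non-zero on the latter.
\end{proof}

\section{Geometric estimates}\label{s:geom}
In this section $\ff$ is a semistable system with integer coefficients, and implied constants may depend on $\ff$. For $T\ge1$ and $\alpha\in\Rb^m$, define automorphisms of $\Rb^{2n}=\Rb^n\oplus\Rb^n$ by
\[
g_T(x,y)=(T^{-1}x,\,Ty),\qquad u(\alpha)(x,y)=(x,\,y+B_\alpha x).
\]
They satisfy
\begin{equation}\label{eq:comm}
u(\alpha+\beta)=u(\alpha)u(\beta),\qquad g_Tu(\alpha)g_T^{-1}=u(T^2\alpha).
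\end{equation}

\begin{definition}
For a subgroup $\Delta$ of a lattice $\Lambda\subset\Rb^{2n}$, let $d(\Delta)$ be the covolume of $\Delta$ in its real span, with $d(0)=1$. The \emph{height} of $\Lambda$ is $H(\Lambda)=\max_\Delta d(\Delta)^{-1}$. We put $\Lambda_{P,\alpha}=g_Pu(\alpha)\Zb^{2n}$, which depends only on $P$ and on $\alpha$ modulo $\Zb^m$.
\end{definition}

Our goal is the following mean value estimate.

\begin{theorem}\label{thm:mean}
For all $\varepsilon>0$ and $P\ge1$, we have $\int_{[0,1]^m}H(\Lambda_{P,\alpha})^s\,d\alpha\ll_\varepsilon P^\varepsilon$.
\end{theorem}

The exponent $s$ cannot be increased, since $H(\Lambda_{P,\alpha})\gg P^n$ when $|\alpha|\le P^{-2}$. We prove the theorem after treating one subgroup at a time.

\subsection{Volumes in the Grassmannian}

\begin{prop}\label{prop:contraction}
There is a constant $C\ge1$, depending only on $\ff$, such that for all $T\ge1$, all $0\le r\le2n$ and all non-zero decomposable $w\in\bigwedge^r\Rb^{2n}$,
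\[
\int_{[0,1]^m}\|g_Tu(\alpha)w\|^{-s}\,d\alpha\le C\|w\|^{-s}.
\]
\end{prop}
\begin{proof}
We may assume $r\ge1$ and $\|w\|=1$. No implied constant below depends on $T$ or $w$. Let $E$ be the subspace represented by $w$, and put
\[
E_\alpha=g_Tu(\alpha)E,\qquad \phi(\alpha)=\|g_Tu(\alpha)w\|.
\]
Let $\Pi_\alpha$ be the orthogonal projection onto $E_\alpha$. Consider the map $\Phi(\alpha)=(\alpha,\Pi_\alpha)$, and its Jacobian $J=\det(D\Phi^\top D\Phi)^{1/2}$. We show that $\int J\ll1$ and that $\phi^{-s}\ll J$.

\medskip\noindent\textbf{Step 1: the volume is bounded.}
We have $\Pi_\alpha=M(M^\top M)^{-1}M^\top$, where the $2n\times r$ matrix $M$ has full rank and is affine-linear in $\alpha$. So on $[0,1]^m$ each coordinate of $\Phi$ takes values in $[-1,1]$, and is a quotient of polynomials of degree at most $4n$ with non-vanishing denominator. Let $\Phi_I$ consist of any $m$ of these coordinates. By B\'ezout's theorem, each fiber of $\Phi_I$ has at most $(4n)^m$ points where $D\Phi_I$ is invertible. The change of variables formula gives $\int|\det D\Phi_I|\le(8n)^m$. By the Cauchy--Binet formula $J\le\sum_I|\det D\Phi_I|$, and hence $\int_{[0,1]^m}J\ll1$.

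\medskip\noindent\textbf{Step 2: a bound for $\phi^{-s}$.}
Fix $\alpha\in[0,1]^m$ and write $\Pi=\Pi_\alpha$. Let the columns of $\binom{Y_1}{Y_2}$ be an orthonormal basis of $E_\alpha$, where $Y_1,Y_2$ are $n\times r$ matrices. Set
\[
A_1=Y_1Y_1^\top,\qquad A_2=I-Y_2Y_2^\top,\qquad \tilde A_i=A_i+T^{-4}I.
\]
Thus $A_1$ is the upper left block of $\Pi$, $A_2$ is the lower right block of $I-\Pi$, and $0\le A_i\le I$.

Let $w'=g_Tu(\alpha)w/\phi$. Since $u(-\alpha)$ is bounded,
\[
\phi^{-2}=\|u(-\alpha)g_T^{-1}w'\|^2\ll\|g_T^{-1}w'\|^2=\det\big(T^2Y_1^\top Y_1+T^{-2}Y_2^\top Y_2\big)=:\delta .
\]
Using $Y_1^\top Y_1+Y_2^\top Y_2=I$ and the identity $\det(I+MM')=\det(I+M'M)$, we compute $\delta$ in two ways:
\begin{align*}
\delta&=T^{-2r}\det\big(I+(T^4-1)A_1\big)\le T^{4n-2r}\det\tilde A_1,\\
\delta&=T^{2r}\det\big(T^{-4}I+(1-T^{-4})A_2\big)\le T^{2r}\det\tilde A_2 .
\end{align*}
Multiplying these and raising to the power $s/4=m/2n$ gives
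\begin{equation}\label{eq:phi}
\phi^{-s}\ll T^{2m}\big(\det\tilde A_1\det\tilde A_2\big)^{m/2n}.
\end{equation}

\medskip\noindent\textbf{Step 3: a bound for $J$.}
By \eqref{eq:comm}, $E_{\alpha+t\beta}=(I+tZ)E_\alpha$, where $Z=T^2\left(\begin{smallmatrix}0&0\\B_\beta&0\end{smallmatrix}\right)$. Hence $\partial_\beta\Pi=(I-\Pi)Z\Pi+\Pi Z^\top(I-\Pi)$. The two terms are orthogonal, so
\[
\|\partial_\beta\Pi\|^2=2\tr\big(Z^\top(I-\Pi)Z\Pi\big)=2T^4\tr(B_\beta A_2B_\beta A_1).
\]
Expanding $\tilde A_i=A_i+T^{-4}I$, we obtain
\[
T^4\|\tilde A_2^{1/2}B_\beta\tilde A_1^{1/2}\|^2=T^4\tr(B_\beta\tilde A_2B_\beta\tilde A_1)\le T^4\tr(B_\beta A_2B_\beta A_1)+3\|B_\beta\|^2\ll\|\partial_\beta\Phi\|^2 .
\]
The two ends are positive definite quadratic forms in $\beta$, so we may compare their determinants. By Lemma~\ref{lem:KN}(a), with $S=\tilde A_2^{1/2}$ and $S'=\tilde A_1^{1/2}$,
\[
J\gg T^{2m}\big(\det\tilde A_1\det\tilde A_2\big)^{m/2n}.
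\]
Together with \eqref{eq:phi}, this gives $\phi^{-s}\ll J$.
\end{proof}

\subsection{From subspaces to lattices}
We use the inequality
\begin{equation}\label{eq:submod}
d(\Delta\cap\Delta')\,d(\Delta\vee\Delta')\le d(\Delta)\,d(\Delta')
\end{equation}
for primitive subgroups of a lattice, where $\Delta\vee\Delta'$ is the smallest primitive subgroup containing both \cite[Lemma 5.6]{EMM}.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Fix $T>1$. Let $M\ge1$ bound the operator norms of $(g_Tu(\alpha))^{\pm1}$ on the exterior algebra for $\alpha\in[0,1]^m$, and fix $0<\eta<M^{-2}$. For a primitive subgroup $\Delta\subseteq\Lambda$ of rank $r$, put
\[
\psi(\Delta)=\eta^{r(2n-r)}d(\Delta)^{-1},\qquad \Psi(\Lambda)=\max_\Delta\psi(\Delta).
\]
Then $\Psi\asymp_TH$. Call $\Delta$ \emph{large} if $\psi(\Delta)\ge M^{-2}\Psi(\Lambda)$.

There is at most one large subgroup of each rank. Indeed, suppose $\Delta\ne\Delta'$ are both large of rank $r$. Then $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$ have ranks $r-i$ and $r+i$ for some $i\ge1$, and \eqref{eq:submod} gives the contradiction
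\[
\Psi(\Lambda)^2\ge\psi(\Delta\cap\Delta')\,\psi(\Delta\vee\Delta')\ge\eta^{-2i^2}\psi(\Delta)\psi(\Delta')\ge\eta^{-2}M^{-4}\Psi(\Lambda)^2>\Psi(\Lambda)^2 .
\]

Let $\gamma=g_Tu(\alpha)$ with $\alpha\in[0,1]^m$. If $\Psi(\gamma\Lambda)=\psi(\gamma\Delta)$, then $\psi(\Delta)\ge M^{-1}\Psi(\gamma\Lambda)\ge M^{-2}\Psi(\Lambda)$, so $\Delta$ is large. Applying Proposition~\ref{prop:contraction} to each large subgroup, we get
\[
\int_{[0,1]^m}\Psi\big(g_Tu(\alpha)\Lambda\big)^s\,d\alpha\le C'\,\Psi(\Lambda)^s
\]
for every lattice $\Lambda$, where $C'=(2n+1)C$ does not depend on $T$.

We iterate this $l\ge1$ times, starting from $\Zb^{2n}$. By \eqref{eq:comm},
\[
g_Tu(\alpha_{l-1})\cdots g_Tu(\alpha_0)=g_{T^l}\,u\big(\alpha_0+T^{-2}\alpha_1+\dots+T^{2-2l}\alpha_{l-1}\big).
\]
For fixed $\alpha_1,\dots,\alpha_{l-1}$, the argument of $u$ runs over a fundamental domain for $\Zb^m$ as $\alpha_0$ does. Hence $\int\Psi(\Lambda_{T^l,\alpha})^s\,d\alpha\le(C')^l$. If $T^{l-1}\le P<T^l$, then $H(\Lambda_{P,\alpha})\ll_T\Psi(\Lambda_{T^l,\alpha})$, so
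\[
\int_{[0,1]^m}H(\Lambda_{P,\alpha})^s\,d\alpha\ll_TP^{\log C'/\log T}.
\]
It remains to take $T$ large in terms of $\varepsilon$.
\end{proof}

We also need to know where the height is close to $P^n$.

\begin{lemma}\label{lem:large}
There is a constant $C_0\ge1$ such that, if $1\le R<P$ and $H(\Lambda_{P,\alpha})\ge P^n/R$, then $|\alpha-a/q|_\infty\le C_0RP^{-2}$ for some $a\in\Zb^m$ and some integer $1\le q\le C_0R$.
\end{lemma}
\begin{proof}
There is a subgroup of $\Zb^{2n}$, with Pl\"ucker vector $w\in\bigwedge^r\Zb^{2n}$, such that $\|g_Pu(\alpha)w\|\le RP^{-n}$. Decompose $\bigwedge^r\Rb^{2n}=\bigoplus_i\bigwedge^i\Rb^n\otimes\bigwedge^{r-i}\Rb^n$. Then $g_P$ acts on the $i$th summand by $P^{r-2i}$, and $u(\alpha)-1$ lowers $i$. Take the largest $i$ for which $w$ has a non-zero component. This component is integral and is the same in $u(\alpha)w$. So $P^{r-2i}\le RP^{-n}<P^{1-n}$, which forces $r=i=n$.

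The subgroup is therefore spanned by the columns of $\binom{M_1}{M_2}$, where $M_1,M_2$ are integral $n\times n$ matrices and $q_1=|\det M_1|$ satisfies $1\le q_1\le R$. Up to sign, the coordinates of $g_Pu(\alpha)w$ in the summand $i=n-1$ are the entries of $P^{2-n}q_1(M_2M_1^{-1}+B_\alpha)$. Thus each entry of $q_1B_\alpha$ is within $RP^{-2}$ of an integer. As the $B_j$ are linearly independent, some fixed integral linear map sends $B_\alpha$ to a fixed positive integer multiple of $\alpha$. Applying this map proves the lemma.
\end{proof}

\section{Minimal models and local points}\label{s:local}
In this section $n>4m$, and implied constants depend only on $n$ and $m$. Heath-Brown \cite{HB} finds a non-trivial zero of any system when the residue field is large. We need a non-singular zero of a semistable system, so we give a proof adapted to that purpose.

\begin{theorem}\label{thm:local}
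There is a constant $q_1(n,m)$ such that every semistable system over a finite extension of $\Qb_p$, whose residue field has $q\ge q_1(n,m)$ elements, has a non-singular zero.
\end{theorem}

\subsection{Minimal models}
Let $\ff$ be such a system, and fix an invariant $\mathcal I$ with $\mathcal I(\ff)\ne0$. A \emph{minimal model} of $\ff$ is an equivalent system with integral coefficients on which $\mathcal I$ has the least possible valuation.

\begin{lemma}\label{lem:minimal}
The reduction of a minimal model has the following property:
\begin{equation}\label{eq:M}
\text{if $A\subseteq\Fb_q^m$ and $U\subseteq\Fb_q^n$ are subspaces and $f_\alpha|_U=0$ for all $\alpha\in A$, then $\dim A\le s\codim U$.}
\end{equation}
\end{lemma}
\begin{proof}
After an integral change of bases, the reductions of the first $a=\dim A$ forms vanish when the first $c=\codim U$ variables do. Multiply these variables by a uniformizer, and divide these forms by it. The new system is integral, so \eqref{eq:inv} and minimality give $2c/n-a/m\ge0$.
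\end{proof}

\subsection{Counting zeros over the residue field}
Now let $\ff$ be a system over $\Fb_q$ satisfying \eqref{eq:M}. Characteristic $2$ is allowed. For a subspace $U\subseteq\Fb_q^n$, let $\nu(U)$ be the number of zeros of $\ff$ in $U$, and let $U_\alpha$ be the radical of the bilinear form $B_\alpha|_U$.

We use the following standard fact. A constructible subset of $\Ab^m_{\Fb_q}$ described by $O(1)$ polynomials of degree $O(1)$ is a disjoint union of $O(1)$ smooth, equidimensional, locally closed $\Fb_q$-subvarieties $Z$ with $\#Z(\Fb_q)\ll q^{\dim Z}$. We call these its \emph{strata}. They are obtained by repeatedly removing singular loci and boundaries, whose degrees are bounded by B\'ezout's theorem.

\begin{lemma}\label{lem:tangent}
Let $Z\subseteq\Ab^m_{\Fb_q}$ be a smooth subvariety on which $B_\alpha|_U$ has constant rank. Let $\alpha\in Z(\Fb_q)$ and $\beta\in T_\alpha Z$. Then $B_\beta$ vanishes on $U_\alpha\times U_\alpha$. If $f_{\alpha'}$ vanishes on $U_{\alpha'}$ for every geometric point $\alpha'$ of $Z$, then $f_\beta$ vanishes on $U_\alpha$.
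\end{lemma}
\begin{proof}
The radicals form a vector bundle over $Z$. Lift $x\in U_\alpha$ to a point $x+\epsilon x'$ of this bundle over $\alpha+\epsilon\beta$, where $\epsilon^2=0$. For $y\in U_\alpha$ we get $0=y^\top B_{\alpha+\epsilon\beta}(x+\epsilon x')=\epsilon\,y^\top B_\beta x$. Under the second hypothesis, the function $(\alpha',x)\mapsto f_{\alpha'}(x)$ vanishes on the total space of the bundle, which is reduced. Hence $0=f_{\alpha+\epsilon\beta}(x+\epsilon x')=\epsilon f_\beta(x)$.
\end{proof}

\begin{prop}\label{prop:count}
Let $\ff$ satisfy \eqref{eq:M}. Then:
\begin{enumerate}[label=(\alph*)]
\item $\nu(U)\ll q^{n-m-(1-s)\codim U}$ for every subspace $U$.
\item $\nu(\Fb_q^n)=q^{n-m}\big(1+O(q^{-\kappa})\big)$.
\item The number of singular zeros of $\ff$ is $O(q^{n-m-1})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\chi$ be a non-trivial additive character, and let $c=\codim U$. Then
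\[
\nu(U)=q^{-m}\sum_{\alpha\in\Fb_q^m}G(\alpha),\qquad\text{where}\quad G(\alpha)=\sum_{x\in U}\chi(f_\alpha(x)),\quad |G(\alpha)|^2=\#U\sum_{h\in U_\alpha}\chi(f_\alpha(h)).
\]
On $U_\alpha$ the form $f_\alpha$ is either zero or, in characteristic $2$, the square of a non-zero linear form. In the second case $G(\alpha)=0$. In the first, $|G(\alpha)|=q^{n-c-r/2}$, where $r$ is the rank of $B_\alpha|_U$.

Let $Z$ be a stratum of the set of $\alpha$ for which the rank is $r$ and $f_\alpha$ vanishes on $U_\alpha$. If $Z$ has a rational point $\alpha$, then Lemma~\ref{lem:tangent} and \eqref{eq:M}, applied to $T_\alpha Z$ and $U_\alpha$, give $\dim Z\le s(c+r)$. So the terms of rank $r$ contribute
\[
\ll q^{-m}\cdot q^{s(c+r)}\cdot q^{n-c-r/2}=q^{n-m-(1-s)c-\kappa r}
\]
to $\nu(U)$. This proves (a). When $c=r=0$, only $\alpha=0$ contributes, by \eqref{eq:M}. This proves (b).

For (c), let $Z$ be a stratum of the set where $B_\alpha$ has a given rank, and let $\alpha\in Z(\Fb_q)$. By Lemma~\ref{lem:tangent}, the forms $f_\beta$ with $\beta\in T_\alpha Z$ are additive on $\ker B_\alpha$. Their common zeros in $\ker B_\alpha$ therefore form a subspace $U$, and $\nu(\ker B_\alpha)=\nu(U)$. By \eqref{eq:M}, $\dim Z\le s\codim U\le(1-s)\codim U$. Part (a) now gives $\nu(\ker B_\alpha)\ll q^{n-m-\dim Z}$. Summing over $\alpha$ and over the strata,
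\[
\sum_{\alpha\in\Fb_q^m}\nu(\ker B_\alpha)\ll q^{n-m}.
\]
Each singular zero is counted at least $q$ times on the left.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $q$ is large, then by Lemma~\ref{lem:minimal} and Proposition~\ref{prop:count} the reduction of a minimal model has a non-singular zero. This zero lifts by Hensel's lemma.
\end{proof}

\begin{corollary}\label{cor:irred}
A semistable system over a number field, with $n>4m$, has a geometrically irreducible zero locus.
\end{corollary}
\begin{proof}
Enlarge the field so that all geometric components of the zero locus in $\Ab^n$ are defined over it. Each has dimension at least $n-m$. At all but finitely many primes, $\ff$ is integral and $\mathcal I(\ff)$ is a unit, so $\ff$ is a minimal model. By Proposition~\ref{prop:count}(b) and the Lang--Weil estimates, there is only one component.
\end{proof}

\section{Cyclotomic points via the circle method}

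\subsection{Counting integral zeros}
We first work over $\Qb$.

\begin{theorem}\label{thm:count}
Let $\ff$ be a semistable system with integer coefficients and $n>4m$, which has a non-singular zero over every $\Qb_p$. Let $\omega\ge0$ be a smooth compactly supported function on $\Rb^n$. Suppose that $\ff:\Rb^n\to\Rb^m$ is a submersion on the support of $\omega$, and that $\omega$ is positive at some zero of $\ff$. Then there is $c>0$ such that
\[
\sum_{x\in\Zb^n,\ \ff(x)=0}\omega(x/P)\sim cP^{n-2m}\qquad\text{as }P\to\infty.
\]
\end{theorem}
\begin{proof}
The sum equals $\int_{[0,1]^m}S(\alpha)\,d\alpha$, where $S(\alpha)=\sum_{x\in\Zb^n}\omega(x/P)e(f_\alpha(x))$. Put $R=P^{1/(2m+4)}$. For $a\in(\Zb/q)^m$ with $\gcd(a,q)=1$, let $\mathfrak M_{a,q}\subset\Rb^m/\Zb^m$ be the box $|\alpha-a/q|_\infty\le RP^{-2}$. For large $P$, the boxes with $q\le2R$ are disjoint. Let $\mathfrak m$ be the complement of the boxes with $q\le R$.

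\medskip\noindent\textbf{Minor arcs.}
By differencing and Poisson summation,
\[
|S(\alpha)|^2\le\sum_{|h|\ll P}\Big|\sum_{x}\omega\Big(\frac xP\Big)\omega\Big(\frac{x+h}P\Big)e(x^\top B_\alpha h)\Big|\ll P^n\sum_{|h|\ll P}\ \sum_{y\in\Zb^n}\big(1+P|y+B_\alpha h|\big)^{-2n-1}.
\]
The last double sum is $\ll\sum_{v\in\Lambda_{P,\alpha}}(1+|v|)^{-2n-1}$. If a lattice $\Lambda\subset\Rb^{2n}$ has successive minima $\lambda_i$, then the number of its points of length at most $t\ge1$ is $\ll\prod_i(1+t/\lambda_i)\ll t^{2n}H(\Lambda)$. Summing dyadically gives
\[
|S(\alpha)|\ll P^{n/2}H(\Lambda_{P,\alpha})^{1/2}.
\]
On $\mathfrak m$ we have $H(\Lambda_{P,\alpha})<C_0P^n/R$, by Lemma~\ref{lem:large} with $R/C_0$ in place of $R$. Since $\frac12=\kappa+s$, Theorem~\ref{thm:mean} yields
\begin{equation}\label{eq:minor}
\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{n/2}\Big(\frac{P^n}R\Big)^{\kappa}\int_{[0,1]^m}H(\Lambda_{P,\alpha})^s\,d\alpha\ll P^{n-2m}R^{-\kappa/2}.
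\end{equation}

\medskip\noindent\textbf{Major arcs.}
Put
\[
S_{a,q}=q^{-n}\sum_{x\bmod q}e\big(f_a(x)/q\big),\qquad V(\gamma)=\int_{\Rb^n}\omega(t)\,e(f_\gamma(t))\,dt .
\]
Let $q\le2R$ and $|\gamma|_\infty\le R$. Splitting $x$ into classes modulo $q$ gives Riemann sums of mesh $q/P$ for a function with gradient $O(R)$. Hence
\begin{equation}\label{eq:major}
S\big(a/q+P^{-2}\gamma\big)=P^n\big(S_{a,q}V(\gamma)+O(R^2/P)\big).
\end{equation}
The boxes with $q\le2R$ have total measure $O(R^{2m+1}P^{-2m})$, so the error term integrates over them to $O(P^{n-2m}/R)$. With \eqref{eq:minor}, we obtain
\begin{equation}\label{eq:total}
P^{2m-n}\int_{[0,1]^m}S(\alpha)\,d\alpha=\Big(\sum_{q\le R}\sum_aS_{a,q}\Big)\int_{|\gamma|_\infty\le R}V(\gamma)\,d\gamma+o(1).
\end{equation}

\medskip\noindent\textbf{The singular integral.}
The pushforward of $\omega\,dt$ under the submersion $\ff$ has a smooth compactly supported density $\rho$, and $\rho(0)>0$. By Fourier inversion, the integral on the right of \eqref{eq:total} tends to $\rho(0)$.

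\medskip\noindent\textbf{The singular series.}
The boxes with $R<q\le2R$ lie in $\mathfrak m$, and $|V(\gamma)|\gg1$ near $\gamma=0$. Integrating the absolute value of \eqref{eq:major} over these boxes and comparing with \eqref{eq:minor}, we find
\[
\sum_{R<q\le2R}\sum_a|S_{a,q}|\ll R^{-\kappa/2}.
\]
This holds for all large $R$, so $\mathfrak S=\sum_q\sum_aS_{a,q}$ converges absolutely. It therefore equals the absolutely convergent product $\prod_p\sigma_p$, where
\[
\sigma_p=\lim_{l\to\infty}p^{-l(n-m)}\,\#\{x\bmod p^l:\ff(x)\equiv0\bmod p^l\}.
\]
By Hensel's lemma, a non-singular zero over $\Qb_p$ makes $\sigma_p$ positive. Thus $\mathfrak S>0$, and the theorem holds with $c=\mathfrak S\rho(0)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:hasse}]
For (a), let $\ff$ be the given system, and let $\ff'$ be its restriction of scalars to $\Qb$, scaled to have integer coefficients. By Lemma~\ref{lem:KN}(b), $\ff'$ is semistable, and it has more than four times as many variables as forms. Since $F\otimes\Qb_p=\prod_{v\mid p}F_v$, it has a non-singular zero over every $\Qb_p$.

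Let $h$ be a form over $F$ that does not vanish identically on $X$. By Corollary~\ref{cor:irred} and the implicit function theorem, the non-singular $F_v$-points are Zariski dense in $X$ for each archimedean place $v$. So $\ff'$ has a non-singular real zero at which $h\ne0$. Apply Theorem~\ref{thm:count} with $\omega$ supported in a small neighborhood of this zero. As $h$ is homogeneous, we obtain a point of $X(F)$ with $h\ne0$.

For (b), let $\ell$ be an odd prime. Then $F(\zeta_\ell)$ is totally imaginary. Each of its residue fields either has characteristic $\ell$ or contains a primitive $\ell$th root of unity, so it has at least $\ell$ elements. If $\ell\ge q_1(n,m)$, then Theorem~\ref{thm:local} provides a non-singular zero at every finite place. In particular the locus of non-singular zeros is non-empty, so it has complex points too. Now apply (a) over $F(\zeta_\ell)$.
\end{proof}

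\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_0(m)$ be the maximum of $3$ and the constants $q_1(n',m')$ with $1\le m'\le m$ and $4m'<n'\le4m+1$. To find a point we may assume $N=4m$. By Proposition~\ref{prop:reduction}, either $X$ contains a non-empty $F$-rational linear space, or some linear section of $X$ is defined by a semistable system of one of these sizes $(n',m')$. In the second case, Theorem~\ref{thm:local} gives non-singular zeros at all finite places, and hence at the complex ones. Theorem~\ref{thm:hasse}(a) then gives an $F$-point.

For general $N\ge4m$, it follows that $X(F)$ meets every $F$-rational $4m$-plane. A closed subset of dimension less than $N-4m$ misses some such plane, which completes the proof of (a).

For (b), we induct on $j$, using the polar construction of \cite{GW}. Suppose $x_0,\dots,x_{j-1}\in F^{N+1}$ span a $(j-1)$-plane in $X$. In a complement to their span, impose the $jm$ linear conditions $x_i^\top B_ly=0$. This leaves a space of dimension at least $N+1-j(m+1)>4m$. By (a) it contains a non-trivial zero $y$, and then $x_0,\dots,x_{j-1},y$ span a $j$-plane in $X$.
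\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) is Theorem~\ref{thm:main} for $F=k(\zeta_\ell)$, whose residue fields have at least $\ell$ elements.

For (b) we use the argument of Tsen and Lang \cite{La}. Say that a field has property $Q(c)$ if, for every $m$, any $m$ quadratic forms over it in more than $cm$ variables have a non-trivial common zero. By (a), the field $\Qb(\mu_\infty)$ has $Q(4)$. Restriction of scalars shows that $Q(c)$ passes to algebraic extensions.

If $K$ has $Q(c)$, then $K(t)$ has $Q(2c)$. Indeed, take a system with $n>2cm$ whose coefficients are polynomials of degree at most $\delta$, and look for a zero in polynomials of degree at most $l$. This gives $m(2l+\delta+1)$ quadratic forms over $K$ in $n(l+1)$ variables, which have a non-trivial zero for large $l$. Hence $k(\mu_\infty)$ has $Q(2^{d+2})$.
\end{proof}

\end{document}
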